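\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[margin=3cm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Ri}{\mathbb{R}_{\mathrm{int}}}
\newcommand{\IC}{\mathsf{IC}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\dd}{\mathrm{d}}
\DeclareMathOperator{\st}{st}

\title{On decidability of zonoids and completeness of integral calculus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
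We prove that, under Andr\'e's period conjecture, every true first order statement about integrals of semialgebraic functions follows from the axioms of ordered fields, the least upper bound principle and the mean value inequality. In particular, under this conjecture, there is an algorithm deciding whether a semialgebraic convex body is a zonoid. Unconditionally, we prove that these axioms become complete once one adds the list of the period functions that have a zero.
\end{abstract}
\maketitle

\section{Introduction}

A \emph{zonoid} is a Hausdorff limit of Minkowski sums of finitely many segments. Recognizing zonoids among convex bodies is an old problem, and Sturmfels asked whether an algorithm can do it when the body is semialgebraic, see \cite{LM,GM}. Lerario and Mathis \cite{LM} showed that the zonoids in a semialgebraic family form a set definable in $\R_{\mathrm{an},\exp}$. They express the condition by a first order formula involving integrals of semialgebraic functions. This leaves open how to find out whether such a formula holds.

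For formulas without integrals the answer is Tarski's theorem: every true sentence about the real field follows from the axioms of ordered fields and the least upper bound principle. In this paper we extend Tarski's theorem to integrals, assuming the standard conjecture on the transcendence of periods.

Semialgebraic sets are defined over $\Q$ unless we say \emph{with parameters}. Let $\mathcal I$ be the smallest collection of functions $\R^n\to\R$, $n\geq0$, that contains the bounded semialgebraic functions and is closed under the operations $F\mapsto\int_0^{x_j}F\,\dd x_j$. We denote by $\Ri$ the ordered field of reals with a function symbol for each such construction. This structure defines the volumes of all semialgebraic families, the logarithm and the exponential. Let $\IC$ be the following recursive list of axioms.
\begin{enumerate}
\item[(A1)] The axioms of ordered fields, and the formulas defining the bounded semialgebraic functions.
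\item[(A2)] Every nonempty subset of the line which is definable with parameters and bounded above has a least upper bound.
\item[(A3)] Let $G=\int_0^{x_j}F\,\dd x_j$, and fix all variables except $x_j$. Then $G(0)=0$, and if $s\leq t$ and $\alpha\leq F\leq\beta$ on $[s,t]$, then $\alpha(t-s)\leq G(t)-G(s)\leq\beta(t-s)$.
\end{enumerate}

\begin{theorem}\label{thm:main}
Assume Andr\'e's period conjecture (Conjecture \ref{conj} below). Then a first order sentence is true in $\Ri$ if and only if it follows from $\IC$. In particular the theory of $\Ri$ is decidable.
\end{theorem}

\begin{corollary}\label{cor:zonoid}
Under the same conjecture, there is a Turing machine which, given $n$ and a formula with rational coefficients defining a convex body in $\R^n$, decides whether this body is a zonoid.
\end{corollary}

Most of the proof needs no conjecture. A \emph{period function} is an integral $\int_{[0,1]^m}h(x,y)\,\dd y$ of an algebraic function without singularities (Definition \ref{def:period}). A \emph{zero statement} is a sentence saying that a given real period function vanishes somewhere in a given open box with rational vertices.

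\begin{theorem}\label{thm:uncond}
The theory of $\Ri$ is axiomatized by $\IC$ together with the true zero statements. It is decidable if and only if, given a real period function $G$ near a compact rational box $B$, one can compute an integer $N>0$ such that $\min_B|G|$ is either zero or at least $1/N$.
\end{theorem}

\begin{remark}
We do not obtain an unconditional answer to the question of Sturmfels. Our algorithm searches for a proof from $\IC$, so its answers are always correct, but we need the conjecture to know that it stops. An unconditional proof of Theorem \ref{thm:main} would solve both Tarski's problem on the real exponential field and the problem of Kontsevich and Zagier \cite{KZ} of deciding whether two periods are equal.
\end{remark}

\begin{remark}
The closest earlier results concern the exponential function. Macintyre and Wilkie \cite{MW} proved that Schanuel's conjecture implies the decidability of $\R_{\exp}$, and characterized this decidability by an effective lower bound like the one in Theorem \ref{thm:uncond}. Berarducci and Gallinaro \cite{BG} proved, under the same conjecture, that $\R_{\exp}$ is axiomatized by definable completeness and the differential equation of $\exp$. Macintyre \cite{Mac} proposed to use Andr\'e's conjecture in the same way for elliptic functions. Here we treat all semialgebraic integrals at once, in any number of variables and including their singularities.
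\end{remark}

\begin{remark}
The proof has three ingredients. First, the germs defined implicitly by period functions are closed under Weierstrass division, and together with $\exp$ they generate $\Ri$. Second, an identity between such germs holds in any model of $\IC$ in which the period functions take their correct values at real points. Picard--Fuchs equations give the identity near a generic point, and the maximum principle propagates it. Third, Andr\'e's conjecture implies that every equation satisfied at a nondegenerate zero of a system of period functions is explained by Stokes' formula, which follows from $\IC$.
\end{remark}

\section{Preliminaries}

\subsection{Zonoids}
Let $K=-K\subset\R^n$ be a convex body, $n\geq2$, with support function $h_K$. The cosine transform $T\varphi(x)=\int_{S^{n-1}}|\langle u,x\rangle|\varphi(u)\,\dd u$ is an automorphism of the space of even smooth functions on the sphere, and by duality of the space of even distributions. The body $K$ is a zonoid exactly when the distribution $\rho=T^{-1}h_K$ is nonnegative, see \cite{GW}.

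\begin{proposition}\label{prop:zonoid}
For $s>1$ and $e\in S^{n-1}$ put $A=(sI-ee^T)^{1/2}$ and
\[
\mu(s,e)=\int_{|u|\leq1}h_K(Au)\,\dd u.
\]
Then $K$ is a zonoid if and only if $(-1)^{n-1}\partial_s^n\mu(s,e)\geq0$ for all $s>1$ and all $e$.
\end{proposition}
\begin{proof}
Polar coordinates on the ellipsoid $\{Au:|u|\leq1\}$ give an even smooth function $\psi_A$ such that $\int_{|u|\leq1}h(Au)\,\dd u=\int_{S^{n-1}}h\psi_A$ for every continuous $h$ positively homogeneous of degree one. Taking $h=|\langle\cdot,x\rangle|$ gives $T\psi_A(x)=c|Ax|$, with $c>0$ depending only on $n$. Hence $\mu(s,e)=c\langle\rho,(s-\langle\cdot,e\rangle^2)^{1/2}\rangle$, and the condition says that
\[
\langle\rho,\kappa_s(\cdot,e)\rangle\geq0,\qquad \kappa_s(x,e)=c_s\,(s-\langle x,e\rangle^2)^{1/2-n},
\]
where $c_s>0$ normalizes the integral over the sphere to one. This holds if $\rho\geq0$.

Conversely, let $\varphi\geq0$ be even and smooth, and let $\varphi_s=\int\kappa_s(\cdot,e)\varphi(e)\,\dd e$. Since $(1-\langle x,\cdot\rangle^2)^{1/2-n}$ is not integrable, $\kappa_s(x,\cdot)$ concentrates at $\pm x$ as $s\to1$, and $\varphi_s\to\varphi$ uniformly. The operator $\varphi\mapsto\varphi_s$ commutes with the spherical Laplacian, so the convergence is in $C^\infty$. Thus $\langle\rho,\varphi\rangle=\lim\langle\rho,\varphi_s\rangle\geq0$.
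\end{proof}

\subsection{Weierstrass systems and o-minimal structures}
By a \emph{Weierstrass system} we mean a sequence $W$ of algebras $\R[x_1,\dots,x_n]\subset W_n\subset\R\{x_1,\dots,x_n\}$ closed under composition, partial derivatives, inverses of units, Weierstrass division, and re-expansion at nearby points, see \cite{vdD,DMiller}. The algebraic power series are an example. A \emph{$W$-function} is an analytic function whose germs, translated to the origin, lie in $W$. We write $\R_W$ for the real ordered field with all real constants and all restrictions of $W$-functions to compact boxes, extended by zero. It is a reduct of $\R_{\mathrm{an}}$.

We use the preparation theorem of Lion and Rolin in the form proved by D.~Miller \cite{DMiller}.

\begin{theorem}\label{thm:prep}
Let $f_j(x,y)$ be finitely many functions on $\R^n\times\R$ definable in $\R_W$. There is a finite partition into definable cells such that, on each cell with open fibers over $\R^n$,
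\[
f_j=a_j(x)\,s^{m_j}\,U_j\big(c_1(x)s^{k_1},\dots,c_N(x)s^{k_N}\big),\qquad s=|y-\xi(x)|^{1/p}>0 .
\]
Here $p>0$, $m_j$ and $k_i$ are integers, $a_j,c_i,\xi$ are definable, the argument of $U_j$ is bounded, and $U_j$ is a positive $W$-function near the closure of its range.
\end{theorem}

By induction on the number of variables, every definable function is piecewise a composition of restricted $W$-functions and semialgebraic functions with parameters. Since $\R_W$ has definable Skolem functions, we get the following.

\begin{corollary}\label{cor:sub}
Let $R\supset\R$ be a real closed subfield of an elementary extension of $\R_W$. If $R$ is closed under the restricted $W$-functions, then it is an elementary substructure.
\end{corollary}

The next result goes back to Ressayre. It is proved in \cite{DMM} for $\R_{\mathrm{an}}$, and in \cite[Theorem B]{DS} for polynomially bounded structures.

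\begin{theorem}\label{thm:exp}
Suppose that $W$ contains the germ of $\exp$. The theory of $(\R_W,\exp)$ is axiomatized by that of $\R_W$ and the following statements: $\exp$ is an increasing isomorphism from the additive group onto the multiplicative group of positive elements; it agrees on $[-1,1]$ with the restricted exponential; and $\exp x>x^n$ for $x>n^2$, $n\geq1$.
\end{theorem}

\subsection{Periods}
Let $D^m\subset\C^m$ be the closed unit polydisc. A \emph{Nash map} is a real analytic map whose components are algebraic over $\Q(x)$.

\begin{definition}\label{def:period}
Let $B\subset\R^n$ be a point or a compact box. An \emph{integrand} near $B$ is a function $h(x,y)$ holomorphic near $B\times D^m$ and algebraic over $\Q(x,y)$. Its \emph{period function} is
\[
F(x)=\int_{[0,1]^m}h(x,y)\,\dd y .
\]
We call $F$ \emph{real} if $h$ is real at real points. A \emph{Stokes sum} is a finite sum of expressions $\partial_{y_j}g-g|_{y_j=1}+g|_{y_j=0}$, where the $g$ are integrands. We write $F\sim G$ if the integrands of $F$ and $G$ differ by a Stokes sum.
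\end{definition}

A period function always comes with its integrand. Period functions are closed under sums, products (using disjoint variables of integration), partial derivatives and composition with Nash maps. On $\R^n$, their real and imaginary parts are real period functions.

For a field $k\subset\C$, let $\OO_k^m$ be the ring of functions holomorphic near $D^m$ and algebraic over $k(y)$, and let $\OO_k=\bigcup_m\OO_k^m$. We call a point of $\R^r$ \emph{generic} if its coordinates are algebraically independent over $\Q$.

\begin{lemma}\label{lem:generic}
Let $a\in\R^r$ be generic and let $k=\Q(a)$.
\begin{itemize}
\item[(i)] The map $h\mapsto h(a,\cdot)$ is an isomorphism from the ring of germs of integrands near $a$ onto $\OO_k$. It identifies the Stokes sums of the two rings.
\item[(ii)] Any finite list of period functions near $a$ is part of a vector $\mathbf F$ of period functions such that $\partial_{x_j}\mathbf F\sim A_j\mathbf F$ for all $j$, where the matrices $A_j$ have entries in $\Q(x)$.
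\end{itemize}
\end{lemma}
\begin{proof}
We first show, following Artin and Mazur \cite{AM}, that every finite subset of $\OO_k^m$ lies in a subring $E\subset\OO_k^m$ which is \'etale over $k[y]$. Let $E_0$ be the normalization of the ring generated by this subset and $k[\sqrt{-1},y]$. Its elements are meromorphic and locally bounded near $D^m$, hence holomorphic. They define a holomorphic section $\sigma$ of the projection $X=(\operatorname{Spec}E_0)(\C)\to\C^m$. The space $X$ is normal of dimension $m$, so its germs are irreducible. Therefore $X$ coincides with the image of $\sigma$ near each point of $\sigma(D^m)$, and the projection is \'etale there.

Let $q_j\in E_0$ generate the ideal of the locus where the projection is not \'etale. They have no common zero on $D^m$, so $\sum q_j\varphi_j=1$ for some $\varphi_j$ holomorphic near $D^m$. Approximating the $\varphi_j$ by polynomials over $\Q(\sqrt{-1})$ gives an element $q$ of this ideal with no zero on $D^m$. We take $E=E_0[1/q]$.

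(i) Write $E=k[y,w_1,\dots,w_l]/(P_1,\dots,P_l)$ with $\det\partial_wP$ invertible, and replace $a$ by $x$ in the coefficients of $P$. The implicit function theorem extends the $w_j$ to integrands near $a$. This proves surjectivity. A nonzero integrand satisfies a polynomial equation over $\Q[x,y]$ with nonzero constant term. This term stays nonzero at $x=a$, which proves injectivity. The isomorphism commutes with $\partial_{y_j}$, with restriction to faces and with complex conjugation.

(ii) We claim that every finitely generated subalgebra of $\OO_k^m$ has finite dimension over $k$ modulo Stokes sums. For $m=0$ it is a finite extension of $k$. In general we may assume that it is a ring $E$ as above. The space $E/\sum_j\partial_{y_j}E$ is the top de Rham cohomology of a smooth affine variety, so it is finite dimensional. Modulo Stokes sums, $\partial_{y_j}E$ lies in the span of the restrictions of $E$ to two faces, and the claim follows by induction on $m$.

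Now identify $k$ with $\Q(x)$ by (i), and choose $E$ containing the given integrands. Being \'etale over $k[y]$, it is stable under the $\partial_{x_j}$. It suffices to add to our list finitely many elements spanning $E$ modulo Stokes sums.
\end{proof}

\begin{remark}\label{rk:param}
We record two consequences of (i). First, let $z\in\R^N$ and let $t$ be a maximal algebraically independent subtuple of $z$. By the case $m=0$, we have $z=\nu(t)$, where $\nu$ is a Nash section of the corresponding coordinate projection.

Second, call $F=\int_{[0,1]^m}h\,\dd y$ a period function \emph{with parameters} near a compact set $X$ if $h$ is real analytic near $X\times[0,1]^m$ and locally algebraic over $\R(x,y)$. Locally, such an $F$ is obtained from a real period function by fixing some variables. Indeed, replacing $h$ by $N^{-m}\sum_{j\in\{0,\dots,N-1\}^m}h(x,(j+y)/N)$ with $N$ large preserves the integral and makes $h$ holomorphic for $y\in D^m$. After a rational affine change of $x$, it then lies in $\OO^{n+m}_{\Q(a)}$ for some generic $a$.
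\end{remark}

The quotient of $\OO_k$ by the Stokes sums is a ring, the product being taken in disjoint variables. Let $\PP(k)$ be its localization at the standard class $\varpi$, defined over $\Q$, whose integral is $2\pi i$. We need the following theorem of Nori and Kontsevich \cite[Chapter 13]{HM}, in the presentation due to Ayoub \cite{Ay1,Ay2}; see also \cite{CG}.

\begin{theorem}\label{thm:torsor}
The algebra $\PP(k)$ is the coordinate ring of the torsor of tensor isomorphisms between the de Rham and Betti realizations of Nori motives over $k$. Integration $\PP(k)\to\C$ corresponds to the comparison isomorphism.
\end{theorem}

We use only the following consequence. The algebra $\PP(k)$ is a filtered union of subalgebras $\PP(M)$ indexed by motives. Each $\PP(M)$ is smooth over $k$, of pure dimension equal to that of the motivic Galois group $G_{\mathrm{mot}}(M)$. The integrals of its elements generate the field $k(\text{periods of }M)$.

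\begin{conjecture}[Andr\'e {\cite[\S23.4]{An}, \cite{Be}}]\label{conj}
For every Nori motive $M$ over a finitely generated field $k\subset\C$,
\[
\operatorname{trdeg}_{\Q}k(\text{periods of }M)\geq\dim G_{\mathrm{mot}}(M).
\]
\end{conjecture}

For number fields this is Grothendieck's period conjecture, and it also contains Schanuel's conjecture. We use it only in the next lemma.

\begin{lemma}\label{lem:null}
Assume Conjecture \ref{conj}. Let $a\in\R^r$ be generic, and let $\phi_1,\dots,\phi_r,\psi$ be period functions vanishing at $a$, with $\dd\phi_1(a),\dots,\dd\phi_r(a)$ linearly independent. Then there are period functions $u,c_1,\dots,c_r$ near $a$ such that
\[
u\psi\sim c_1\phi_1+\dots+c_r\phi_r\qquad\text{and}\qquad u(a)\neq0 .
\]
\end{lemma}
\begin{proof}
Let $k=\Q(a)$. By Lemma \ref{lem:generic}(i), integration gives a ring homomorphism $\PP(k)\to\C\{x-a\}$. Choose $M$ so that $\PP(M)$ contains the classes of $\psi$ and of the $\phi_j$. Let $\mathfrak p\subset\PP(M)$ be the kernel of evaluation at $a$. The local ring $\PP(M)_{\mathfrak p}$ is regular, and its dimension is
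\[
\dim G_{\mathrm{mot}}(M)-\operatorname{trdeg}_kk(\text{periods of }M)\leq\operatorname{trdeg}_\Q k=r .
\]
Let $\mathfrak m$ be its maximal ideal. The homomorphism $\PP(M)_{\mathfrak p}\to\C\{x-a\}$ is local, so a linear relation among the $\phi_j$ in $\mathfrak m/\mathfrak m^2$ would give one among their differentials. Hence the $\phi_j$ form a basis of $\mathfrak m/\mathfrak m^2$, and they generate $\mathfrak m$.

Thus $u\psi=\sum c_j\phi_j$ in $\PP(M)$ for some $u\notin\mathfrak p$. After multiplication by a power of $\varpi$, this is an identity in $\OO_k$ modulo Stokes sums. We conclude by Lemma \ref{lem:generic}(i).
\end{proof}

\subsection{Implicit period functions}

\begin{definition}
A \emph{presentation} consists of real period functions $G$ and $\Phi=(\Phi_1,\dots,\Phi_l)$ near a point $(0,w^0)\in\R^n\times\R^l$ at which $\partial_w\Phi$ is invertible. It defines the germ $f(x)=G(x,w(x))$, where
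\[
\Phi(x,w(x))=\Phi(0,w^0),\qquad w(0)=w^0 .
\]
We denote by $\WW_n$ the set of germs that have a presentation.
\end{definition}

Taking some $\Phi_j$ equal to $w_j$ introduces arbitrary real constants. By Remark \ref{rk:param}, allowing period functions with parameters therefore gives the same germs.

\begin{proposition}\label{prop:weier}
$\WW$ is a Weierstrass system, and it contains the germ of $\exp$.
\end{proposition}
\begin{proof}
Joining systems of equations shows that $\WW$ is closed under sums, products, composition and implicit functions, hence under inverses of units. It is closed under derivatives by Cramer's rule, and clearly under re-expansion. It contains the germ of $\exp$ because
\begin{equation}\label{eq:log}
\log x=\int_0^1\frac{x-1}{1+y(x-1)}\,\dd y .
\end{equation}

Let $P(a,t)=t^d+a_1t^{d-1}+\dots+a_d$. We show that every $f(x,t)\in\WW$ can be divided by $P$, with quotient and remainder in $\WW$ as germs in $(x,a,t)$. If $f$ is a period function with parameters, these are
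\[
\frac1{2\pi i}\oint\frac{f(x,\zeta)\,\dd\zeta}{P(a,\zeta)(\zeta-t)}\qquad\text{and}\qquad
\frac1{2\pi i}\oint\frac{P(a,\zeta)-P(a,t)}{\zeta-t}\,\frac{f(x,\zeta)\,\dd\zeta}{P(a,\zeta)},
\]
over a small circle. Cutting the circle into Nash arcs and taking real parts, we see that they are period functions with parameters.

In general we may add $f$ to the unknowns of its presentation. It then suffices to divide the solution $w(x,t)$ of a system $\Phi(x,t,w)=0$ with parameters, normalized by $w(0,0)=0$. Let $V=\sum_{j<d}b_jt^j$ with unknown $b_j\in\R^l$, and require that the remainder of $\Phi(x,t,V)$ modulo $P$ vanish. By the previous case, this is a square system in $b$ given by period functions with parameters. At $(x,a)=0$ it is solved by the Taylor polynomial of $w(0,t)$. Its differential there is multiplication by $\partial_w\Phi$ on $(\R[t]/t^d)^l$, which is invertible. So it has a solution $b(x,a)$ in $\WW$, and then $\Phi(x,t,V)=PQ$ with $Q$ in $\WW$. On the other hand,
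\[
\Phi(x,t,V)=\Lambda\,(V-w),\qquad \Lambda=\int_0^1\partial_w\Phi\big(x,t,w+y(V-w)\big)\,\dd y .
\]
The entries of $\Lambda$ are period functions with parameters of $(x,t,w,V)$, so $\Lambda$ is an invertible matrix over $\WW$. The required division is $w=V-P\Lambda^{-1}Q$.

We finish by the usual argument of Malgrange. Let $f$ be regular of order $d$ in $t$, and divide it by $P$. The quotient is a unit. The coefficients of the remainder vanish at the origin, and their Jacobian in $a$ is triangular and invertible there. Setting them equal to zero defines $a(x)$ in $\WW$ such that $f$ is a unit times $P(a(x),t)$. Division by $f$ thus reduces to division by $P$.
\end{proof}

The next proof follows the method of Lion and Rolin \cite{LR}, see also \cite{ClM} and, for semialgebraic functions, \cite{Ka}. We have to check that every analytic function it produces is a period function.

\begin{proposition}\label{prop:definable}
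Every function in $\mathcal I$ is definable in $(\R_\WW,\exp)$.
\end{proposition}
\begin{proof}
In this proof all semialgebraic functions and period functions are with parameters. Let $\mathscr C_n$ be the algebra of functions on $\R^n$ generated by the semialgebraic functions, the logarithms of the positive ones, and the functions $F\circ\theta$ extended by zero. Here $\theta$ is a bounded semialgebraic map on a subset of $\R^n$, and $F$ is a period function near the closure of its range. The elements of $\mathscr C_n$ are definable in $(\R_\WW,\exp)$, and these algebras are stable under semialgebraic substitutions. So it suffices to show that $\int_0^1f(x,y)\,\dd y\in\mathscr C_n$ whenever $f\in\mathscr C_{n+1}$ is integrable in $y$ for every $x$.

Apply Theorem \ref{thm:prep}, for the system of algebraic power series, to all semialgebraic functions occurring in $f$, and refine the cells to respect their domains. On a cell, $s$ ranges over an interval $(\alpha(x),\beta(x))$, and we may assume that $\alpha\equiv0$ or $\alpha>0$. Put
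\[
\lambda=\alpha/\beta,\qquad v=s/\beta,\qquad u=\lambda/v .
\]
A bounded monomial $a(x)s^k$ is a bounded function of $x$ times a nonnegative power of $u$ or of $v$. This applies to the arguments of the units, and to the monomial factors of the components of the maps $\theta$. Using \eqref{eq:log} for the logarithms of the units, we are left with the integral over $\lambda<v<1$ of a finite sum of terms
\[
A(x)\,v^j(\log v)^l\,F(c(x),u,v),\qquad A\in\mathscr C_n,\quad j\in\mathbb Z,\quad l\geq0 .
\]
Here $c$ is a bounded semialgebraic map having $\lambda$ as a component, and $F$ is a period function near the closure of the range of $(c,u,v)$. By compactness and a further partition, we may assume that $c(x)$ stays in a small neighborhood of a point $c^0$ in the closure of its range. Let $\lambda^0$ be the corresponding component of $c^0$.

If $\lambda^0>0$, the substitution $v=\lambda+(1-\lambda)t$ turns the integral of each term into $A(x)$ times a period function of $c$.

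Suppose $\lambda^0=0$. Fix a small $\epsilon>0$ such that the integrand of $F$ is holomorphic for $|u|,|v|\leq2\epsilon$ and $c$ near $c^0$, and assume $\lambda<\epsilon^2$. The range $\epsilon\leq v\leq1$ is treated as before. When $\lambda>0$, so is the range $\epsilon\leq u\leq1$, with $u$ as variable of integration. On the remaining range, Laurent's decomposition gives $F(c,u,v)=F_+(c,v)+F_-(c,u)$, where
\[
F_+=\frac1{2\pi i}\oint_{|\zeta|=2\epsilon}\frac{F(c,\lambda/\zeta,\zeta)}{\zeta-v}\,\dd\zeta,\qquad
F_-=\frac u{2\pi i}\oint_{|\zeta|=2\epsilon}\frac{F(c,\zeta,\lambda/\zeta)}{\zeta(\zeta-u)}\,\dd\zeta
\]
are period functions. When $\lambda\equiv0$ we simply take $F_+=F(c,0,v)$. By the symmetry between $u$ and $v$, it remains to find a primitive of $v^j(\log v)^lH(c,v)$, for a period function $H$ near $\{c^0\}\times[0,\epsilon]$.

Taylor's formula with integral remainder writes $v^jH$ as a sum of negative powers of $v$, with period functions of $c$ as coefficients, and a period function $H_0(c,v)$. The former terms have elementary primitives. For the latter, put $H_1(c,v)=\int_0^1H_0(c,tv)\,\dd t$. Then
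\[
\int_0^v(\log t)^lH_0(c,t)\,\dd t=v(\log v)^lH_1(c,v)-l\int_0^v(\log t)^{l-1}H_1(c,t)\,\dd t,
\]
and we conclude by induction on $l$. If $\lambda>0$, the values of the primitive at $\epsilon$ and $\lambda/\epsilon$ lie in $\mathscr C_n$. If $\lambda\equiv0$, the primitive of the whole integrand is a finite sum $\sum_{i\leq0,\,l\geq0}A_{il}(x)v^i(\log v)^l+o(1)$ with $A_{il}\in\mathscr C_n$. By integrability it has a finite limit as $v\to0$, and this limit must be $A_{00}(x)$.
\end{proof}

\subsection{Calculus in a model}
Let $R$ be a model of $\IC$ and let $C=R[\sqrt{-1}]$. By (A2), the field $R$ is real closed, and a continuous definable function attains its maximum on a nonempty closed bounded definable set \cite{CMiller}. The usual proofs then give, for definable maps, the mean value inequality, the contraction principle (minimize the displacement) and the implicit function theorem. They also give the maximum modulus principle on a disc of $C$ for a definable holomorphic function $g$ of class $C^2$. Indeed $|g|^2+\epsilon|\zeta|^2$ has positive Laplacian for every $\epsilon>0$ in $R$.

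An element $z\in C$ bounded by an integer has a standard part $\st z\in\C$. It is \emph{infinitesimal} if $\st z=0$.

Let $F$ be a period function with integrand $h$, and let $B\subset\C^n$ be a compact rational box near which it is defined. The real and imaginary parts of $h|_{B\times[0,1]^m}$, extended by zero, are bounded semialgebraic functions. We integrate them in $y_m,\dots,y_1$, in this order, and set $y=(1,\dots,1)$. The resulting terms define a function $F^R:B(R)\to C$.

\begin{lemma}\label{lem:calc}
The following hold in every model $R$ of $\IC$.
\begin{itemize}
\item[(i)] The values of $F^R$ do not depend on the box. The map $F\mapsto F^R$ commutes with sums, products, composition with Nash maps and complex partial derivatives.
\item[(ii)] If $F\sim G$ near $B$, then $F^R=G^R$ on $B(R)$.
\item[(iii)] $\st F^R(x)=F(\st x)$.
\item[(iv)] Let $\Phi(x,w)$ be a system of real period functions with $\partial_w\Phi$ invertible at a real point $(x^0,w^0)$. Let $c\in R^l$ have standard part $\Phi(x^0,w^0)$. There are small rational complex balls $U\ni x^0$ and $V\ni w^0$ such that, for $x\in U(R)$, the equation $\Phi^R(x,w)=c$ has a unique solution $w^R(x)\in V(R)$. The map $w^R$ is definable, smooth, holomorphic and real at real points. Its standard part is the usual implicit function.
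\end{itemize}
\end{lemma}
\begin{proof}
Let $F_j$ be the iterated integrals of finitely many Lipschitz semialgebraic functions $h_j$ on boxes $B_j\times[0,1]^m$. We claim that, for $x_j\in B_j(R)$ and $\lambda_j\in C$,
\begin{equation}\label{eq:norm}
\Big|\sum_j\lambda_jF_j^R(x_j)\Big|\leq\max_{y\in[0,1]^m}\Big|\sum_j\lambda_jh_j(x_j,y)\Big| .
\end{equation}
We argue by induction on $m$, counting $y_1$ among the $x$ variables. The inequality for $m-1$ shows that the inner integrals are continuous in $y_1$. By (A3) they are the derivatives of their primitives, and the mean value inequality gives \eqref{eq:norm}.

Thus $F^R(x)$ depends only on the function $h(x,\cdot)$, and it depends on it linearly. Moreover, definable primitives are unique up to a constant. So integrating in a variable that does not occur has no effect, and an integral of a product in disjoint variables factors. Applying \eqref{eq:norm} to $h(x',y)-h(x,y)-\partial_xh(x,y)(x'-x)$, which is $O(|x'-x|^2)$, we may differentiate under the integral sign. This proves (i).

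For (ii), integrate $\partial_{y_j}g-g|_{y_j=1}+g|_{y_j=0}$ in $y_m,\dots,y_{j+1}$. By the same argument the result has the form $\partial_{y_j}\Gamma-\Gamma|_{y_j=1}+\Gamma|_{y_j=0}$, and its integral in $y_j$ vanishes.

For (iii), approximate $h$ uniformly by polynomials over $\Q(\sqrt{-1})$ in the real coordinates. The estimates hold in every real closed field, and polynomials have their usual integrals, so \eqref{eq:norm} applies.

For (iv), let $A$ be a rational matrix close to $\partial_w\Phi(x^0,w^0)^{-1}$. The strict inequalities that make $w\mapsto w-A(\Phi(x,w)-\st c)$ a contraction of a small closed ball hold for $\Phi^R$ and $c$ too, by (iii). We apply the contraction principle and the implicit function theorem in $R$.
\end{proof}

\section{Proof of Theorems \ref{thm:main} and \ref{thm:uncond}}

We say that a model $R$ of $\IC$ \emph{has the correct periods} if it contains $\R$ as a subfield and $F^R(a)=F(a)$ for every real period function $F$ and every real point $a$ of its domain. In such a model, Lemma \ref{lem:calc}(iv) with $c=\Phi(0,w^0)$ attaches to each presentation of a germ $f$ a function
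\[
f^R(x)=G^R(x,w^R(x))
\]
on a ball $U(R)$ around the origin.

\begin{proposition}\label{prop:identity}
Suppose that $R$ has the correct periods. If a presentation defines the zero germ $f$, then $f^R(x)=0$ for every infinitesimal $x$.
\end{proposition}
\begin{proof}
For $n=0$ this is the hypothesis on $R$, so let $n>0$. Choose a real point $x^0\neq0$ so small that $U$ contains the ball $|x|\leq2|x^0|$. We also require that every polynomial over $\Q$ vanishing at $z^0=(x^0,w(x^0))$ vanish on the whole graph of $w$. This excludes only countably many proper analytic subsets. We first show that $f^R$ vanishes near $x^0$.

The point $x^0$ is generic. Complete it to a maximal algebraically independent subtuple $t^0=(x^0,s^0)$ of $z^0$, and write $z^0=\nu(t^0)$ as in Remark \ref{rk:param}. The graph of $w$ satisfies the minimal equations of the components of $\nu$, whose roots at $t^0$ are simple. Hence, near $z^0$, it lies in the image of $\nu$.

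The differential $\partial_s(\Phi\circ\nu)$ is injective at $t^0$. So there is a subsystem $\phi$ of $\Phi\circ\nu$ with $\partial_s\phi$ invertible there. Let $s(x)$ and $s^R(x)$ be the solutions of $\phi(x,s)=\phi(t^0)$ over $\R$ and over $R$. Then $\nu(x,s(x))=(x,w(x))$, and therefore $\Psi=(\Phi\circ\nu,G\circ\nu)$ is constant on the graph of $s$. We claim that $\Psi^R$ is constant on the graph of $s^R$ over a complex ball of real radius around $x^0$.

By Lemma \ref{lem:generic}(ii), $\Psi$ is part of a vector $\mathbf F$ with $\partial_{t_j}\mathbf F\sim A_j\mathbf F$. Let $\mathbf X$ be a vector of indeterminates, and extend $\partial_{t_j}$ to $\Q(t)[\mathbf X]$ by $\partial_{t_j}\mathbf X=A_j\mathbf X$. Let $J\in\Q(t)[\mathbf X]$ be the expression for $\det\partial_s\phi$. The vector fields
\[
\xi_i=\partial_{x_i}-\sum_l\big((\partial_s\phi)^{-1}\partial_{x_i}\phi\big)_l\,\partial_{s_l}
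\]
act as derivations of the Noetherian ring $S=\Q(t)[\mathbf X,1/J]$. Apply all nonempty words in the $\xi_i$ to the indeterminates corresponding to $\Psi$. Finitely many of the results, say $Y_1,\dots,Y_p$, generate the same ideal as all of them. We include the words of length one among the $Y_j$. Then $\xi_iY_j=\sum_lc_{ijl}Y_l$ with $c_{ijl}\in S$.

Now substitute $t=(x,s^R(x))$ and $\mathbf X=\mathbf F^R(t)$. No denominator vanishes at the generic point $t^0$. By Lemma \ref{lem:calc}(i) and (ii), the derivation $\xi_i$ becomes $\partial/\partial x_i$. We obtain a definable vector function $Y$ such that $|\dd Y|\leq\kappa|Y|$ on a complex ball around $x^0$, where $\kappa$ and the radius are positive real numbers. We take the radius smaller than $1/(2\kappa)$. Since $R$ has the correct periods, $Y(x^0)$ has the same value as over $\R$, namely zero. The mean value inequality gives $\max|Y|\leq\frac12\max|Y|$ on the closed ball. So $Y=0$, which proves the claim.

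By the uniqueness of $w^R$, we have $\nu(x,s^R(x))=(x,w^R(x))$ on a complex ball of real radius around $x^0$. Hence $f^R=0$ on this ball.

Finally, let $x$ be infinitesimal, and put $\gamma(\zeta)=f^R(x+\zeta(x^0-x))$ for $|\zeta|\leq1$. This function vanishes on an arc of the unit circle of positive real length. If $\omega=e^{2\pi i/N}$ with $N$ a large integer, the product $\prod_{j<N}\gamma(\omega^j\zeta)$ vanishes on the whole unit circle of $C$. The maximum principle gives $f^R(x)^N=0$.
\end{proof}

\begin{theorem}\label{thm:elementary}
A model of $\IC$ that has the correct periods is an elementary extension of $\Ri$.
\end{theorem}
\begin{proof}
Let $R$ be such a model. Two presentations of the same germ can be joined to a presentation of their difference. By Proposition \ref{prop:identity}, the values of $f^R$ at infinitesimal points therefore depend only on $f\in\WW_n$. It follows that $f\mapsto f^R$ is a homomorphism of $\R$-algebras. It preserves the coordinate functions, commutes with rational linear substitutions, and satisfies $\st f^R(x)=f(0)$.

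We interpret a restricted $\WW$-function at a point $z$ of its box by evaluating its germ at $\st z$ on $z-\st z$. Over a real neighborhood of any point this uses a single presentation. By compactness, the resulting function is definable in $R$.

\smallskip
\emph{Step 1: $R$ is an elementary extension of $\R_\WW$.} Let $f_1,\dots,f_q\in\WW_n$, and suppose that the $f_j^R(\epsilon)$ satisfy a semialgebraic condition with real parameters, for some infinitesimal $\epsilon\in R^n$. We claim that the $f_j$ satisfy the same condition at real points arbitrarily close to the origin.

We use induction on $n$, the case $n=0$ being clear. Replacing the $f_j$ by polynomials in them, we may assume that the condition prescribes their signs. We discard the zero germs. After a rational linear change of coordinates $(x',t)$, Proposition \ref{prop:weier} gives $f_j=u_jP_j$, with $u_j$ a unit and $P_j\in\WW_{n-1}[t]$. This identity holds in $R$, and $u_j^R(\epsilon)$ has the sign of $u_j(0)$. For real $\delta>0$, the existence of $t$ with $|t|<\delta$ giving the $P_j$ the required signs is a semialgebraic condition on their coefficients. It holds at the projection of $\epsilon$ to $R^{n-1}$, so the claim follows by induction.

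By Tarski's theorem, every existential sentence in the language of $\R_\WW$ can be rewritten as follows: there is a point $z$ of a compact box at which finitely many $\WW$-functions, including the coordinates, satisfy a semialgebraic condition. If the sentence has a witness $z$ in $R$, the claim applied at $\st z$ gives a real witness. Hence $R$ embeds in an elementary extension of $\R_\WW$, and we conclude by Corollary \ref{cor:sub}.

\smallskip
\emph{Step 2: the exponential.} Let $L\in\mathcal I$ be the primitive of the function equal to $1/t$ for $t\geq1$ and to zero otherwise. By (A3), in $R$ the function $L$ is continuous, $L(1)=0$, and $L'(t)=1/t$ for $t>1$. Therefore $L(st)=L(s)+L(t)$ for $s,t\geq1$. Since $L(t^2)=2L(t)$, axiom (A2) shows that $L$ is unbounded. So $L$ is an increasing bijection $[1,\infty)\to[0,\infty)$.

Its inverse extends to a definable increasing isomorphism $\exp:R\to R^{>0}$ with $\exp'=\exp$. By Step 1, the restricted exponential satisfies the same differential equation with the same initial value, so the two functions agree on $[-1,1]$. The function $x-nL(x)$ increases for $x\geq n$. It is nonnegative at $n^2$, because $L(n)\leq2(\sqrt n-1)\leq n/2$. Thus $\exp x>x^n$ for $x>n^2$. By Theorem \ref{thm:exp}, $(R,\exp)$ is an elementary extension of $(\R_\WW,\exp)$.

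\smallskip
\emph{Step 3: the integrals.} By Proposition \ref{prop:definable}, each $F\in\mathcal I$ is defined by a formula of $(\R_\WW,\exp)$. Let $F^*$ be the function that this formula defines in $(R,\exp)$. It suffices to show that $F^*$ is the interpretation $F^R$ of the symbol $F$.

For semialgebraic $F$ this is (A1). Suppose it holds for $F$, let $G=\int_0^{x_j}F\,\dd x_j$, and fix the other variables in $R$. By Step 2 and o-minimality, $F^*$ is bounded on bounded intervals and continuous outside a finite set, and $G^*$ satisfies (A3). Since $G^R$ satisfies (A3) too, the definable function $G^R-G^*$ is continuous, vanishes at the origin, and has derivative zero outside a finite set. Hence $G^R=G^*$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:uncond}]
Let $R$ be a model of $\IC$ and of the true zero statements. Introduce a constant $c_a$ for each $a\in\R$. Consider the equations
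\[
c_1=1,\qquad c_a+c_b=c_{a+b},\qquad c_ac_b=c_{ab},\qquad F^R(c_{a_1},\dots,c_{a_n})=c_{F(a_1,\dots,a_n)},
\]
where $F$ ranges over the real period functions near $(a_1,\dots,a_n)$. Taking a sum of squares, we see that the solvability of any finite number of these equations follows from a true zero statement. By the compactness theorem, all of them can be solved simultaneously in an elementary extension of $R$. This extension has the correct periods. By Theorem \ref{thm:elementary}, $R$ satisfies the theory of $\Ri$.

If this theory is decidable, we find $N$ by testing $N=1,2,\dots$. Conversely, $\min_B|G|$ can be computed to any precision, so knowing $N$ we can decide whether it vanishes. We can then enumerate the true zero statements. A complete theory with recursively enumerable axioms is decidable.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The axioms $\IC$ are true in $\Ri$. By Theorem \ref{thm:uncond}, it suffices to show that every true zero statement holds in every model $R$ of $\IC$. So let $G$ be a real period function with a zero in an open rational box $\Omega\subset\R^n$.

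We first find a zero of $G$ that is also a nondegenerate zero of a square system, by a variant of Wilkie's argument \cite{Wi}. For $a\in\Omega$, let $q(a)$ be the dimension of the span of the differentials at $a$ of all real period functions vanishing at $a$. Choose a zero $a$ of $G$ for which $q=q(a)$ is maximal. Let $f_1,\dots,f_q$ be real period functions vanishing at $a$ with independent differentials, and let $Z$ be the manifold they define near $a$.

By Cramer's rule, the tangent bundle of $Z$ has a frame of vector fields whose coefficients are real period functions. By the definition of $q$, these vector fields preserve the set of real period functions vanishing at $a$. So all derivatives of $G|_Z$ vanish at $a$, and $G|_Z=0$. If $q<n$, we could move along $Z$ to make one of its free coordinates rational, and this would increase $q$. Hence $q=n$.

Write $a=\nu(t^0)$ with $t^0\in\R^r$ generic, as in Remark \ref{rk:param}. Since $\nu$ is an immersion, $r$ of the functions $f_j\circ\nu$, say $\phi_1,\dots,\phi_r$, have independent differentials at $t^0$. By Lemma \ref{lem:null},
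\[
u\cdot(G\circ\nu)\sim c_1\phi_1+\dots+c_r\phi_r,\qquad u(t^0)\neq0 .
\]
By Lemma \ref{lem:calc}(iv), there is $t\in R^r$ with $\st t=t^0$ and $\phi^R(t)=0$. Parts (i) and (ii) of that lemma give $u^R(t)\,G^R(\nu(t))=0$, and part (iii) gives $u^R(t)\neq0$. So $\nu(t)\in\Omega(R)$ is a zero of $G^R$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:zonoid}]
We may assume $n\geq2$. A convex body $K$ is a zonoid if and only if it has a center of symmetry and $K-K$ is a zonoid. The function $\mu$ attached to $K-K$ in Proposition \ref{prop:zonoid} is the volume of the bounded set
\[
\{(u,t):|u|\leq1,\ 0\leq t\leq h_{K-K}(Au)\},
\]
which depends semialgebraically on $(s,e)$. This volume is an alternating sum of values of an iterated primitive of the characteristic function, taken at the vertices of any box containing the set. From the formula defining $K$ we can therefore write down a sentence of $\Ri$ which is true exactly when $K$ is a zonoid. We enumerate the proofs from $\IC$ until we meet this sentence or its negation. By Theorem \ref{thm:main}, one of the two appears.
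\end{proof}

\begin{thebibliography}{99}
\bibitem{An} Y. Andr\'e, \emph{Une introduction aux motifs}, Panoramas et Synth\`eses 17, Soc. Math. France, 2004.
\bibitem{AM} M. Artin, B. Mazur, On periodic points, \emph{Ann. of Math.} 81 (1965), 82--99.
\bibitem{Ay1} J. Ayoub, L'alg\`ebre de Hopf et les groupes de Galois motiviques d'un corps de caract\'eristique nulle, I, \emph{J. Reine Angew. Math.} 693 (2014), 1--149.
\bibitem{Ay2} J. Ayoub, Periods and the conjectures of Grothendieck and Kontsevich--Zagier, \emph{Eur. Math. Soc. Newsl.} 91 (2014), 12--18.
\bibitem{BG} A. Berarducci, F. Gallinaro, On the elementary theory of the real exponential field, arXiv:2603.08365.
\bibitem{Be} C. Bertolin, Third kind elliptic integrals and 1-motives, with a letter of Y. Andr\'e and an appendix by M. Waldschmidt, \emph{J. Pure Appl. Algebra} 224 (2020), 106396.
\bibitem{CG} U. Choudhury, M. Gallauer, An isomorphism of motivic Galois groups, \emph{Adv. Math.} 313 (2017), 470--536.
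\bibitem{ClM} R. Cluckers, D. J. Miller, Stability under integration of sums of products of real globally subanalytic functions and their logarithms, \emph{Duke Math. J.} 156 (2011), 311--348.
\bibitem{vdD} L. van den Dries, On the elementary theory of restricted elementary functions, \emph{J. Symbolic Logic} 53 (1988), 796--808.
\bibitem{DMM} L. van den Dries, A. Macintyre, D. Marker, The elementary theory of restricted analytic fields with exponentiation, \emph{Ann. of Math.} 140 (1994), 183--205.
\bibitem{DS} L. van den Dries, P. Speissegger, The field of reals with multisummable series and the exponential function, \emph{Proc. London Math. Soc.} 81 (2000), 513--565.
\bibitem{GM} F. Gesmundo, C. Meroni, The geometry of discotopes, arXiv:2111.01241.
\bibitem{GW} P. Goodey, W. Weil, Centrally symmetric convex bodies and the spherical Radon transform, \emph{J. Differential Geom.} 35 (1992), 675--688.
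\bibitem{HM} A. Huber, S. M\"uller-Stach, \emph{Periods and Nori motives}, Springer, 2017.
\bibitem{Ka} T. Kaiser, Integration of semialgebraic functions and integrated Nash functions, \emph{Math. Z.} 275 (2013), 349--366.
\bibitem{KZ} M. Kontsevich, D. Zagier, Periods, in \emph{Mathematics unlimited: 2001 and beyond}, Springer, 2001, 771--808.
\bibitem{LM} A. Lerario, L. Mathis, On tameness of zonoids, arXiv:2011.10598.
\bibitem{LR} J.-M. Lion, J.-P. Rolin, Int\'egration des fonctions sous-analytiques et volumes des sous-ensembles sous-analytiques, \emph{Ann. Inst. Fourier} 48 (1998), 755--767.
\bibitem{Mac} A. Macintyre, The elementary theory of elliptic functions I: the formalism and a special case, in \emph{O-minimal structures, Lisbon 2003}, Cuvillier, 2005.
\bibitem{MW} A. Macintyre, A. J. Wilkie, On the decidability of the real exponential field, in \emph{Kreiseliana}, A K Peters, 1996, 441--467.
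\bibitem{CMiller} C. Miller, Expansions of dense linear orders with the intermediate value property, \emph{J. Symbolic Logic} 66 (2001), 1783--1790.
\bibitem{DMiller} D. J. Miller, A preparation theorem for Weierstrass systems, \emph{Trans. Amer. Math. Soc.} 358 (2006), 4395--4439.
\bibitem{Wi} A. J. Wilkie, Model completeness results for expansions of the ordered field of real numbers by restricted Pfaffian functions and the exponential function, \emph{J. Amer. Math. Soc.} 9 (1996), 1051--1094.
\end{thebibliography}

\end{document}
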